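\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\begin{document}

\title{Immortal Solutions of the Cross Curvature Flow Converge to Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The evolution equation}

We prove that a negatively curved solution of the cross curvature flow on a closed 3-manifold which exists for all time converges, after rescaling, to a hyperbolic manifold. The convergence always holds in the Gromov--Hausdorff sense, and it is smooth unless the curvature degenerates at a stretched exponential rate. We do not prove long time existence.

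Chow and Hamilton \cite{CH} introduced the flow and conjectured long time existence and convergence for every negatively curved initial metric. Their main theorem is that an integral $J$, which measures the distance from constant curvature, does not increase. Buckland \cite{Bu} completed the proof of short time existence. Convergence was proved near a hyperbolic metric by Knopf and Young \cite{KY}, and for metrics whose universal cover is a hypersurface of Minkowski space by Andrews, Chen, Fang and McCoy \cite{ACFM}. DeBlois, Knopf and Young \cite{DKY} studied symmetric metrics on a solid torus. The preprint \cite{Liao} claims the whole conjecture, but it treats the trace of the gradient term in (\ref{LP}) below as a square, and this trace has no sign. The later survey \cite{BIS} lists the conjecture as open.

Let $M$ be a closed connected 3-manifold. We regard the Einstein tensor $P=\mathrm{Rc}-\frac12Rg$ as an endomorphism. Its eigenvalues $\lambda_1,\lambda_2,\lambda_3$ are the negatives of the principal sectional curvatures. Put
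\[
N=\det P,\qquad n=N^{1/3},\qquad h=NP^{-1},\qquad H=\tr h .
\]
The cross curvature flow (XCF) is $\partial_tg=2h$, and $J=\int_M(\frac13\tr P-n)\,d\mu$. A smooth solution is \emph{immortal} if it is defined and negatively curved for $0\leq t<\infty$. We normalize it by
\[
\hat g=\kappa g,\qquad \kappa=(4t)^{-1/2},
\]
and use hats for quantities computed from $\hat g$.

\begin{theorem}\label{A}
Let $g(t)$ be any immortal solution of the XCF on $M$. As $t\to\infty$, the manifolds $(M,\hat g(t))$ have injectivity radius bounded below and converge in the measured Gromov--Hausdorff sense to a closed manifold $X$ of curvature $-1$ with $\pi_1X\cong\pi_1M$. Moreover
\[
\int_M\min\{|\hat P-I|,|\hat P-I|^2\}\,d\hat\mu\leq Ct^{-1/4},\qquad
\int_M(\det P)^{1/2}d\mu\to\vol X .
\]
\end{theorem}

By geometrization and Mostow rigidity, $X$ is $M$ with its hyperbolic metric. The proof does not use geometrization.

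\begin{theorem}\label{B}
Suppose in addition that
\[
\sup_{M\times[t_j,2t_j]}\log\left(1+|\mathrm{Rm}|+H^{-1}\right)=o(t_j^{1/4})
\]
for some sequence $t_j\to\infty$. Then $\hat g(t)$ converges in $C^\infty$ to a metric of curvature $-1$ on $M$.
\end{theorem}

This hypothesis is also necessary for smooth convergence. It holds in particular if $|\mathrm{Rm}|\leq Ct^{-1/2}$, because (\ref{logN}) and the maximum principle then bound $H\geq3n^2$ below by a power of $t$.

Positive constants $c,C$ may depend on the solution but not on time, and $|U|$ denotes volume. We often use that $g(t)$ increases with $t$.

\section{Evolution of the Einstein tensor}

Let $L=\partial_t-P^{k\ell}\nabla_k\nabla_\ell$ and $L_*=L+H$. Since $\nabla_iP^{ij}=0$, we have $\frac d{dt}\int u\,d\mu=\int L_*u\,d\mu$. By \cite[Section 3]{CH},
\[
\partial_tP^{ij}=\nabla_k\nabla_\ell(P^{k\ell}P^{ij}-P^{ik}P^{j\ell})-Ng^{ij}-HP^{ij}.
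\]
Commuting derivatives gives $\nabla_k\nabla_\ell P^{ik}=(3h-HI)^i_\ell$, and hence
\begin{equation}\label{LP}
LP^i_j=-\nabla_\ell P^{ik}\nabla_kP^\ell_j-2N\delta^i_j .
\end{equation}
For a field of endomorphisms $A$ put $Z_A^k=A^\ell_i\nabla_\ell P^{ik}$. Then $Z_I=0$ and
\begin{equation}\label{Z}
\dv Z_A=\nabla_kA^\ell_i\,\nabla_\ell P^{ik}+\tr\left(A(3h-HI)\right).
\end{equation}

Let $W=h/H=P^{-1}/\tr P^{-1}$. Its eigenvalues $w_i$ are positive and have sum $1$. At a point, in an orthonormal eigenbasis of $P$, define
\[
T_{kij}=\Big(\frac{\lambda_k}{\lambda_i\lambda_j}\Big)^{1/2}\nabla_kP_{ij},\qquad
\theta_k=\sum_iw_iT_{kii},\qquad\theta_k'=\sum_iw_iT_{iik},
\]
\[
Q_1=\frac12\sum(T_{ki\ell}-T_{\ell ik})^2,\qquad
Q_2=\sum w_i(2T_{ki\ell}^2-T_{ki\ell}T_{\ell ik})\geq\sum w_iT_{ki\ell}^2 .
\]
The Bianchi identity reads $\sum_kT_{kik}=0$. We write $|\nabla u|_P^2=P(\nabla u,\nabla u)$. Formula (\ref{logN}) and the integral of (\ref{trP}) below are from \cite{CH}.

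\begin{lemma}\label{evol}
Under the XCF,
\begin{align}
L_*\tr P&=3N-\dv Z_P,\label{trP}\\
L\log N&=Q_1-2H,\label{logN}\\
L\log\tr P^{-1}&=-Q_2+|\theta|^2+2H|W|^2,\label{logV}\\
L\log H&\geq2\dv Z_W-4H|W|^2.\label{logH}
\end{align}
Also $|\nabla\log N|_P^2\leq2Q_1$ and $|\nabla\log\tr P^{-1}|_P^2=|\theta|^2\leq\frac23Q_2$.
\end{lemma}

\begin{proof}
The three equations follow from (\ref{LP}), (\ref{Z}) and the chain rule. The first gradient bound follows from $\sum_iT_{kii}=\sum_{i\neq k}(T_{kii}-T_{iik})$. For the second, $\sum_kT_{kik}^2\geq\frac32T_{iii}^2$ by the Bianchi identity, and $2x^2+2y^2-2xy\geq\frac32x^2$. Hence $Q_2\geq\frac32\sum w_iT_{kii}^2\geq\frac32|\theta|^2$.

By (\ref{Z}),
\[
\dv Z_W=-\sum w_\ell T_{ki\ell}T_{\ell ik}+\theta\cdot\theta'+H(3|W|^2-1).
\]
As $H=N\tr P^{-1}$, the left side of (\ref{logH}) minus the right side is
\[
Q_1-Q_2+2\sum w_\ell T_{ki\ell}T_{\ell ik}+|\theta-\theta'|^2-|\theta'|^2 .
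\]
This quadratic form splits into four blocks. The components with three distinct indices contribute $2(w_1T_{123}^2+w_2T_{231}^2+w_3T_{312}^2)$. There is one further block for each index. For the index $3$, put $x_i=T_{3ii}$, $s_i=T_{ii3}$ and $p_i=x_i-s_i$, so that $p_3=0$. The block equals
\begin{gather*}
(w_1p_2^2+w_2p_1^2)+(w_1s_1^2+w_3x_1^2)+(w_2s_2^2+w_3x_2^2)\\
+\sum_{i<j}w_iw_j\left((s_i-s_j)^2-(p_i-p_j)^2\right).
\end{gather*}
To check this, note that the second line is a difference of variances, and that what remains is linear in $w$ and can be evaluated at the vertices $w_i=1$. Since $w_iw_j(x-y)^2\leq w_ix^2+w_jy^2$, the three brackets on the first line dominate the three negative terms on the second.
\end{proof}

\section{Monotonicity and the size of the curvature}

Let $q=H/(3n^2)\geq1$. We first place $J=J_0$ in a family of monotone integrals. For $\beta>0$ their decrease controls every component of $\nabla P$.

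\begin{proposition}
For all sufficiently small $\beta>0$, the function $\Psi=nq^{-\beta}$ satisfies $L_*\Psi\geq N+c\Psi Q_2$ with $c=c(\beta)>0$. In particular $J_\beta=\int(\frac13\tr P-\Psi)\,d\mu$ is nonincreasing.
\end{proposition}

\begin{proof}
Up to a constant, $\log\Psi=\frac{1-\beta}3\log N-\beta\log\tr P^{-1}$. Lemma \ref{evol} gives $|\nabla\log\Psi|_P^2\leq\frac5{18}Q_1+\frac{10}3\beta^2Q_2$, and so
\[
L_*\Psi\geq\Psi\Big(\frac{1-6\beta}{18}Q_1+\frac{\beta-10\beta^2}3Q_2\Big)
+Nq^{1-\beta}\Big(1-6\beta\big(|W|^2-\tfrac13\big)\Big).
\]
Since $q^{-3}=27w_1w_2w_3$, we have $|W|^2-\frac13\leq C(1-q^{-1/2})$. For small $\beta$ the last bracket is therefore at least $q^{-1/2}$.
\end{proof}

Fix such a $\beta$ and let $\varphi=2\tr P-3n-3\Psi\geq2(\tr P-3n)$. By Lemma \ref{evol}, $3L_*n\geq nH+\frac13nQ_1$. Thus
\begin{equation}\label{phi}
L_*\varphi\leq-2\dv Z_P-\mathcal G,\qquad
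\mathcal G=3N(q-1)+\tfrac13nQ_1+c\Psi Q_2 .
\end{equation}
Where $q\leq4$, all eigenvalues of $P$ are comparable to $n$ and $\mathcal G\geq c|\nabla P|^2$. From now on the solution is immortal. With $\mathcal D(t)=\int\mathcal G\,d\mu$, we have
\begin{equation}\label{finite}
\int\varphi\,d\mu\leq C,\qquad\int_0^\infty\mathcal D\,dt<\infty .
\end{equation}
Moreover $Ln=-\frac23nH+O(nQ_1)$ and $|\nabla n|_P^2=O(n^2Q_1)$. Hence, for any function $\xi(n,t)$ with $|\xi|/n+|\xi_n|+n|\xi_{nn}|$ bounded,
\begin{equation}\label{transport}
\frac d{dt}\int\xi\,d\mu=\int(\xi_t+3n^2\xi-2n^3\xi_n)\,d\mu+O(\mathcal D).
\end{equation}

To control large values of $n$ we use a variant of McKean's inequality \cite{Mc}. Let $a$ be the least eigenvalue of $P$, let $\tilde M$ be the universal cover, and let $\Gamma=\pi_1M$.

\begin{lemma}\label{hardy}
If $u$ is Lipschitz with compact support in $\tilde M$, or in the quotient of $\tilde M$ by a cyclic subgroup of $\Gamma$, then $\int au^2\leq\int|\nabla u|^2$.
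\end{lemma}

\begin{proof}
Use polar coordinates about a point, or about the closed geodesic. Along each ray solve $y'+y^2=a$ with $y(0)=0$. By Riccati comparison the volume element $j$ satisfies $j'\geq2yj$, so $(yj)'\geq(a+y^2)j$. Therefore
\[
\int(a+y^2)u^2j\leq-2\int uu'yj\leq\int(y^2u^2+u'^2)j .
\]
Now integrate over the rays.
\end{proof}

Given $\lambda>0$, let $u_\lambda$ be the product of $(n-\lambda)_+$ with a fixed cutoff function of $q$, equal to $1$ for $q\leq3$ and to $0$ for $q\geq4$. Then
\begin{equation}\label{ul}
|\nabla u_\lambda|^2\leq C\mathcal G\,1_{n>\lambda},\qquad
N1_{n\geq3\lambda/2}\leq Cau_\lambda^2+\tfrac16\mathcal G\,1_{n>\lambda}.
\end{equation}

\begin{proposition}\label{scale}
The integral $\int n^{3/2}d\mu$ increases to a finite limit $v>0$, and
\[
\varepsilon(t):=\int_{n\geq2\kappa}n^{3/2}d\mu\to0 .
\]
In particular $\vol(M,g(t))\to\infty$.
\end{proposition}

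\begin{proof}
The monotonicity is in \cite{CH}, and follows from Lemma \ref{evol}. A fixed partition of unity has bounded gradients, since $g(t)\geq g(0)$. So Lemma \ref{hardy} gives $\int au^2\leq C\int(|\nabla u|^2+u^2)$ on $M$. Take $u=u_\lambda$ with $\lambda$ a large constant. The last term is absorbed because $a\geq c\lambda$ where $u_\lambda\neq0$. By (\ref{ul}), $\int_{n\geq n_0}N\leq C\mathcal D$ for some constant $n_0$.

Let $\psi(n)$ be a cutoff equal to $1$ for $n\leq n_0$ and to $0$ for $n\geq2n_0$. By (\ref{transport}), $\frac d{dt}\int n^{3/2}\psi=O(\mathcal D)$, so this integral has a finite limit $v$. Also $\int n^{3/2}(1-\psi)\leq C\mathcal D$, and $\liminf\mathcal D=0$. By monotonicity $\int n^{3/2}\to v$, and hence $\int n^{3/2}(1-\psi)\to0$.

Now let $x=\kappa^2/n^2$ and $\chi(x)=(x-1)^2(x+1)^{-7/4}$. Then
\[
(\partial_t-2n^3\partial_n)x=(1-x)/t,\qquad(x-1)\chi'\geq\chi/4 .
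\]
Since $\chi$ grows like $x^{1/4}$, we may take $\xi=n^{3/2}\psi\chi$ in (\ref{transport}) for $t\geq1$. Its integral $y$ satisfies $y'\leq-y/(4t)+C\mathcal D$. Thus $y\to0$, and so $\varepsilon(t)\to0$.
\end{proof}

\section{Metrics with integral curvature bounds}

This section concerns arbitrary negatively curved metrics on $M$. Each nontrivial element of $\Gamma$ lies in a unique maximal cyclic subgroup. This subgroup is the centralizer of the element and is its own normalizer. For $x\in\tilde M$ put
\[
\iota(x)=\min_{\gamma\neq1}d(x,\gamma x),\qquad
r(x)=\min_{\gamma\gamma'\neq\gamma'\gamma}\max\{d(x,\gamma x),d(x,\gamma'x)\}.
\]
These are $2$-Lipschitz functions on $M$, with $\iota\leq r$. Let $\sigma=\min\iota$ and $r_*=\min r$.

Call $x$ \emph{thin} if $\iota(x)<r(x)$. The elements moving a thin point by less than $r(x)$ lie in one maximal cyclic subgroup, which depends equivariantly on $x$ and is locally constant. So a connected set of thin points has cyclic or trivial stabilizer, and the closed ball $\bar B(x,r(x))$ always contains a point with $\iota=r$. Since nontrivial elements have translation length at least $\sigma$,
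\begin{equation}\label{count}
\text{an orbit meets }B(x,s)\text{ in at most }1+2s/\sigma\text{ points if }2s<r(x).
\end{equation}

The first estimate uses the geodesic flow in the manner of Croke \cite{Cr}.

\begin{lemma}\label{sob}
Let $u$ be a Lipschitz function on $M$ and $U=\{u\neq0\}$.
\begin{enumerate}
\item If $|U|\leq s^3$, then $\int_{\iota\geq2s}u^2\leq2|U|^{2/3}\int|\nabla u|^2$. If also $\iota\geq2s$ on $U$, then $\|u\|_6\leq C\|\nabla u\|_2$.
\item If $|U|\leq(r_*/4)^3$, then $\int au^2\leq C(1+\|a\|_{3/2})\int|\nabla u|^2$.
\end{enumerate}
Here $C$ is universal.
\end{lemma}

\begin{proof}
Let $b=|U|^{1/3}$ and $\iota(x)\geq2s$. The exponential map at $x$ is injective up to radius $b$ and does not decrease volume. So at least half of the geodesics from $x$ reach a zero of $u$ within distance $b$. Thus $u(x)^2$ is at most $2b$ times the average of $\int_0^b|\nabla u|^2$ over the geodesics from $x$. Integrating in $x$ and using the invariance of Liouville measure gives the first inequality.

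Apply it to the dyadic truncations of $|u|$. With $v_j=2^{6j}|\{|u|>2^j\}|$, we get
\[
v_{j+1}\leq Cv_j^{2/3}\int_{2^j<|u|<2^{j+1}}|\nabla u|^2 .
\]
Summing gives $(\sum v_j)^{1/3}\leq C\int|\nabla u|^2$, which is the Sobolev inequality.

For (2), use a cutoff function of $\iota/r_*$ to write $u=u_1+u_2$, with $u_1$ supported in $\{\iota\leq3r_*/4\}$ and $u_2$ in $\{\iota\geq r_*/2\}$. By (1), $\|\nabla u_j\|_2\leq C\|\nabla u\|_2$. Each component of $\{\iota<r_*\}$ lifts to a cyclic quotient of $\tilde M$, so Lemma \ref{hardy} applies to $u_1$. For $u_2$ use the H\"older and Sobolev inequalities.
\end{proof}

Let $V(s)=|B(x,s)|$ in $\tilde M$, and let $A$ be the shape operator of the sphere of radius $s$. Then $V''=\int\tr A$ and $V'''=\int(2\det A-\mathrm{Rc}(\nabla d,\nabla d))$. The Gauss equation and the Gauss--Bonnet theorem give the familiar identity
\begin{equation}\label{area}
V''(s)=8\pi s+\int_{B(x,s)}\big(\tr P+P(\nabla d,\nabla d)\big)\,d\mu .
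\end{equation}
It is linear in the curvature, so $L^1$ bounds suffice for convergence.

\begin{lemma}\label{balls}
Let $k\in\{0,1\}$. If $\int_{B(x_i,10s)}|P-kI|\to0$ for a sequence of metrics and points $x_i\in\tilde M$, then $B(x_i,s)$ converges in the measured Gromov--Hausdorff sense to the ball of radius $s$ in the simply connected space of curvature $-k$.
\end{lemma}

\begin{proof}
For $p\in B(x_i,s)$, let $\psi_p$ be $\exp_p^{-1}$ followed by the exponential map of the model space. It is a diffeomorphism, uniformly Lipschitz on $B(p,9s)$. By (\ref{area}), the functions $V,V',V''$ centered at $p$ converge on $[0,9s]$ to those of the model.

At a small radius $b$ we have $A\geq1/b$, and $\exp_p$ does not decrease lengths. It follows that the means over directions of $|bA-I|$, and of the distance of $d\exp_p$ from an isometry, are $O(b^2)+o(1)$. The integral of $|P-kI|$ along a ray from radius $b$ to $9s$ tends to zero in the mean. Solving the Jacobi equation and letting $b\to0$, we see that $d\psi_p^{-1}$ tends to an isometry in measure. Since the total volumes converge, $\psi_p$ preserves volume up to an error $o(1)$ in total variation. All of this is uniform in $p$.

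Let $\psi=\psi_{x_i}$. For each $p$, most rays from $p$ spend little time where $|d\psi|>1+o(1)$. Hence $d(\psi p,\psi p')\leq d(p,p')+o(1)$ for all $p'\in B(p,4s)$ outside a set of volume $o(1)$. By the Lipschitz bound this holds for all such $p'$.

Conversely, let $p,p'\in B(x_i,s)$ and $2b=d(p,p')$. The balls of radius $b$ about $p$ and $p'$ are disjoint. Their images fill the balls of radius $b+o(1)$ about $\psi p$ and $\psi p'$ up to volume $o(1)$. So $d(\psi p,\psi p')\geq2b-o(1)$.
\end{proof}

We use equivariant Gromov--Hausdorff convergence as in \cite{FY}.

\begin{lemma}\label{limit}
Let $k\in\{0,1\}$, let $g_i$ be negatively curved metrics on $M$, and let $U_i\subset M$ be the image of $B(z_i,R_i)$, where $R_i\to\infty$. Suppose that $r(z_i)\leq C$, that $r\geq1/C$ on $U_i$, and that for some $\epsilon_i\to0$,
\[
\int_{U_i}(\tr P-C)_+\leq C\sigma_i,\qquad\int_{U_i}(|P-kI|-\epsilon_i)_+\to0 .
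\]
Then $k=1$, and a subsequence of $(\tilde M,g_i,z_i,\Gamma)$ converges, together with its volume, to $(\mathbb H^3,z,G)$. The group $G$ is discrete, torsion free and nonabelian. If $\gamma_i\to1$, then $\gamma_i=1$ for large $i$.
\end{lemma}

\begin{proof}
For $s\leq1/(3C)$, the first integral bound and (\ref{count}) give $\int_{B(x,s)}\tr P\leq CV(s)+C'$. So (\ref{area}) bounds the volume of these balls. Volumes of balls are also at least Euclidean, and a covering argument bounds $|B(z_i,R)|$ for each $R$.

Within distance $C$ of $z_i$ there is a point which every nontrivial element moves by at least $1/C$. Counting its translates shows that $B(z_i,R)\to M$ has bounded multiplicity. Hence $\int_{B(z_i,R)}|P-kI|\to0$, and Lemma \ref{balls} identifies the limit space. The same point shows that $G$ is discrete and proves the last assertion.

Relations in $G$ therefore hold for the approximating elements when $i$ is large. So $G$ is torsion free. Since $r(z_i)\leq C$, it contains two elements no nonzero powers of which commute. Discrete groups of Euclidean motions are virtually abelian by Bieberbach's theorem, so $k\neq0$.
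\end{proof}

\begin{lemma}\label{flat}
There is $c_0\in(0,1)$, independent of the metric, such that $r(x)\geq c_0s$ whenever the integral of $\tr P$ over the ball of radius $s$ about $x$ in $M$ is at most $c_0\sigma$.
\end{lemma}

\begin{proof}
Otherwise there are examples in which this integral is $o(\sigma_i)$ and $R_i=s_i/(4r(x_i))\to\infty$. Start at $z=x_i$, and move to a point of $B(z,R_ir(z))$ with $r<r(z)/2$ for as long as there is one. This ends at a point $z_i$ with $B(z_i,R_ir(z_i))\subset B(x_i,s_i)$. Rescaling so that $r(z_i)=1$ contradicts Lemma \ref{limit} with $k=0$.
\end{proof}

\section{Noncollapsing}

We return to the flow and show that no part of $M$ carrying a nonabelian group lags behind the expansion.

\begin{proposition}\label{nc}
For large $t$ we have $r_*(t)\geq ct^{1/4}$ and $\int_{n\geq3\kappa}N\,d\mu\leq C\mathcal D$.
\end{proposition}

\begin{proof}
Let $\lambda=\max\{2\kappa,16\varepsilon(t)^{2/3}r_*^{-2}\}$. Then $|\{n>\lambda\}|\leq(r_*/4)^3$, and $\int a^{3/2}\leq v$. So Lemma \ref{sob}(2) and (\ref{ul}) give
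\begin{equation}\label{high}
\int_{n\geq3\lambda/2}N\,d\mu\leq C\mathcal D .
\end{equation}
The first assertion implies that $\lambda=2\kappa$ for large $t$, and hence implies the second. Suppose that the first is false.

\emph{Step 1: $r_*$ is bounded.} Since $r_*$ is nondecreasing and $\mathcal D$ is integrable, there are $t_i\to\infty$ at which $\kappa r_*^2\to0$ and $t\mathcal D\leq1$. At these times $\lambda r_*^2\to0$, and by (\ref{finite}) and (\ref{high}),
\begin{equation}\label{tail}
\int(\tr P-5\lambda)_+\,d\mu\leq C+C\kappa^{-2}\mathcal D\leq C .
\end{equation}
Let $y_i\in\tilde M$ minimize $r$ at time $t_i$. Recall that $\sigma(t_i)\geq\sigma(0)$. If $r_*\to\infty$, the metrics $r_*^{-2}g(t_i)$ contradict Lemma \ref{limit} with $k=0$. Thus $r_*$ is bounded.

Let $\rho$ be the distance from $\Gamma y_i$ in $g(t_i)$. The first paragraph of the proof of Lemma \ref{limit} bounds the volume of $\{\rho\leq R\}\subset M$ for each $R$, uniformly in $i$. By (\ref{tail}), after passing to a subsequence, $\int_{\rho\leq R}\tr P$ converges for each integer $R$, with limits bounded in $R$. So there is a nondecreasing function $i(s)$ such that
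\begin{equation}\label{annulus}
\sup_{i\geq i(s)}\int_{\sqrt s\leq\rho\leq s^2}\tr P\,d\mu\to0\qquad\text{as }s\to\infty .
\end{equation}

\emph{Step 2: the geometry at large distances.} Consider the metrics $s^{-2}g(t_i)$ with $i\geq i(s)$, and measure $\rho$ in them. A \emph{blow-down} is an ultralimit of $\tilde M$ with these metrics as $s\to\infty$, based at points where $\rho$ is bounded. It is a complete CAT(0) space; see \cite{BH}. By (\ref{annulus}), (\ref{count}) and Lemmas \ref{flat} and \ref{balls}, there is $c_1\in(0,1)$ such that each ball $B(x,c_1\rho(x))$ in a blow-down is Euclidean, and the volumes converge there.

Local geodesics in a CAT(0) space minimize, so the whole ball $B(x,\rho(x))$ is Euclidean. Let $p$ be a limit of orbit points with $d(x,p)=\rho(x)$. In Euclidean coordinates on this ball, the segment to $p$ is a radius with endpoint $p^*$, and
\begin{equation}\label{support}
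\rho(x')\leq d(x',p)\leq|x'-p^*|,\qquad\text{with equality at }x'=x .
\end{equation}
Hence $\rho^2-|x'|^2$ is locally concave, and $\mathfrak m=3-\frac12\Delta\rho^2$ is a nonnegative measure on $\{\rho>0\}$.

We claim that $\mathfrak m$ cannot vanish on a component $\Omega$ of $\{1<\rho<4\}$ containing a point $x$ with $\rho(x)=2$. If it does, then $\rho^2-|x'|^2$ is concave and harmonic, hence locally affine, and (\ref{support}) is locally an equality. By connectedness $\rho=d(\cdot,p)$ on all of $\Omega$. The component of $\{\rho=2\}$ through $x$ is a complete surface of constant positive curvature, so it is compact. It lies at positive distance from the rest of the sphere of radius $2$ about $p$.

However, the approximating spheres in $\tilde M$ are connected. They also contain points with $\rho=o(1)$, since $\iota(y_i)$ is bounded and so a cyclic orbit of the center goes to infinity in steps of size $o(1)$. This contradiction proves the claim.

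\emph{Step 3: the volume growth is less than cubic.} Let $\phi\geq0$ be smooth and positive exactly on $(1,4)$, and let $\Phi'(\rho)=\rho\phi(\rho)$. Let $\chi\geq0$ be a smooth radial function on $\mathbb R^3$ of integral $1$, positive at $0$ and supported within distance $c_1/10$ of it. In the metric $s^{-2}g(t_i)$ define
\begin{align*}
K(z)={}&\int_{\tilde M}\frac{\chi(d(x,z))}{\int\chi(d(x,\cdot))}\,(3\phi+\rho\phi')(\rho(x))\,dx\\
&-\int_{\tilde M}(\Delta\chi)(d(x,z))\,\big(\Phi(\rho(x))-\Phi(\rho(z))\big)\,dx .
\end{align*}
The second integrand is antisymmetric in $x$ and $z$, so $\int_MK=\int_M(3\phi+\rho\phi')$. The function $K$ vanishes outside $\{\frac12\leq\rho\leq5\}$. In any blow-down it converges to
\[
\chi*\big(3\phi+\rho\phi'-\Delta\Phi(\rho)\big)=\chi*(\phi\,\mathfrak m)\geq0 .
\]
Thus $K\geq-o(1)$ as $s\to\infty$.

Let $\mathcal B_\delta(x)\subset\tilde M$ be the set of points joined to $x$ by a path of length less than $1/\delta$ in $\{\frac13<\rho<6\}$. There is $\delta>0$ such that, for large $s$,
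\[
\int_{\mathcal B_\delta(x)}K_+\geq\delta\qquad\text{whenever }2\leq\rho(x)\leq5 .
\]
Otherwise we could take a blow-down, follow the segment from $x$ toward the orbit until $\rho=2$, and contradict the claim of Step 2. The relation $z\in\mathcal B_\delta(x)$ is symmetric, and $|\mathcal B_\delta(z)|\leq C$ because small balls are almost Euclidean. Integrating in $x$ over $M$, we obtain
\[
\int_M(3\phi+\rho\phi')\geq c\,|\{2\leq\rho\leq5\}|-o(1)\,|\{\tfrac12\leq\rho\leq5\}| .
\]

Write this in terms of $g(t_i)$ and integrate against $ds/s$ over $[R_0,R]$, with $R_0$ large and fixed and $i\geq i(R)$. The left side becomes
\[
-\Big[s^{-3}\int_M\phi(\rho/s)\,d\mu\Big]_{s=R_0}^{s=R}\leq C(R_0).
\]
For $\rho\geq5R_0$, the integral of $s^{-4}$ over $[\rho/5,2\rho]\cap[R_0,R]$ is at most twice its integral over $[\rho/5,\rho/2]\cap[R_0,R]$. So the negative term is absorbed there, while the region $\rho<5R_0$ contributes at most $C(R_0)$. Hence
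\[
\int_{5R_0\leq\rho\leq2R}\rho^{-3}d\mu\leq C(R_0)\qquad\text{for }i\geq i(R).
\]
Since $R$ is arbitrary, for any $\epsilon>0$ there are arbitrarily large fixed $s$ such that $|\{s/2\leq\rho\leq2s\}|\leq\epsilon s^3$ along a subsequence.

\emph{Step 4: a contradiction.} On the collar $0.9s\leq\rho\leq1.1s$ we have $r\geq c_0s/3$ by Lemma \ref{flat}. If $\epsilon$ is small, the volume bound forces every point of the collar to be thin. Choose a smooth closed surface in the collar which separates $\{\rho\leq0.9s\}$ from $\{\rho\geq1.1s\}$ in $M$, and let $\Sigma$ be its preimage in $\tilde M$. Each component of $\Sigma$ has a cocompact cyclic or trivial stabilizer, so it lies in a tube about a geodesic. The complement of a tube is connected, so one side of that component lies in the tube too.

Let $O$ be the component of $\tilde M\setminus\Sigma$ containing $y_i$. For large $s$ its stabilizer is nonabelian, so neither $O$ nor any translate lies in a tube. Distinct translates would be separated by a component of $\Sigma$. Hence $O$ is $\Gamma$-invariant. As $O$ is connected and $\rho<1.1s$ on it, the elements moving $y_i$ by at most $3s$ generate $\Gamma$.

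We may take $y_i$ in a fixed compact set. Since $g(t_i)\geq g(0)$, this generating set is constant along a subsequence, and then $d(y_i,\gamma y_i)$ is bounded for each $\gamma$. Fix a triangulation of $M$, send its lifted vertices equivariantly to $\Gamma y_i$ by a rule independent of $i$, and extend by geodesic coning. The resulting map of $M$ is homotopic to the identity, so it is onto. By convexity of balls, $\rho$ is bounded on its image uniformly in $i$. Thus $\vol(M,g(t_i))$ is bounded, contrary to Proposition \ref{scale}.
\end{proof}

\section{Approach to a hyperbolic manifold}

Take $\xi=n\,\omega(n/\kappa)$ in (\ref{transport}), where $\omega(z)=(z^2-1)^2/(z^2+1)^2$. With $z=n/\kappa$,
\[
\xi_t+3n^2\xi-2n^3\xi_n=N\omega(z)\Big(1-\frac{16}{z^2+1}\Big)\leq N1_{n\geq3\kappa}.
\]
So Proposition \ref{nc} and (\ref{finite}) give
\begin{equation}\label{omega}
\int\big(\varphi+n\,\omega(n/\kappa)\big)\,d\mu\leq C .
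\end{equation}

For the rest of the proofs we use $\hat g$ and the time $\tau=\frac14\log4t$, and we drop the hats. Only $\mathcal D$ and $\varepsilon(t)$ keep their old meaning. Now $\partial_\tau g=2h-2g$, and we set $L=\partial_\tau-P^{k\ell}\nabla_k\nabla_\ell$ and $L_*=L+H-3$. The right side of (\ref{LP}) gains the term $2P$. The function
\[
f=\tr P-3-\tfrac32\log(H/3)
\]
satisfies $f\geq c\min\{|P-I|,|P-I|^2\}$. Indeed $\tr P\geq\sqrt{3H}$, and for $P=I+p$ we have $f=\frac14|p|^2+\frac1{12}(\tr p)^2+O(|p|^3)$.

\begin{proposition}\label{entropy}
For large $\tau$ we have $\int f\,d\mu\leq Ce^{-\tau}$.
\end{proposition}

\begin{proof}
By (\ref{trP}) and (\ref{logH}), $L_*f+2f\leq-\dv(Z_P+3Z_W)+\mathcal R$, where
\[
\mathcal R=3N+\tr P-3-3H+6H|W|^2-\tfrac32(H-1)\log(H/3).
\]
This function of $P$ vanishes together with its first derivatives at $I$. It is negative near $P=0$, and it is always at most $3N+\tr P+C$. Hence
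\begin{equation}\label{R}
\mathcal R\leq3N1_{n\geq3}+C\tr P\,\min\{1,|P-I|^2\}.
\end{equation}
The last term is at most $Cf$. It is also at most $C(\varphi+n\omega(n))$, whose integral is $O(e^{-\tau})$ by (\ref{omega}). By Proposition \ref{nc} and scaling, $y=e^\tau\int f\,d\mu$ therefore satisfies
\[
\frac{dy}{d\tau}\leq-y+C+C\mathcal D\frac{dt}{d\tau}.
\]
So $y$ is bounded.
\end{proof}

It remains to exclude cusps. As in Hamilton's work on the Ricci flow \cite{Ha}, we use rigidity to show that the limit persists in time. The Mostow--Prasad theorem \cite{Pr} says that isomorphic lattices in $\mathrm{Isom}(\mathbb H^3)$ are conjugate. Lattices are finitely presented, so there are only countably many conjugacy classes of them.

\medskip
\begin{proof}[Proof of Theorem \ref{A}]
The integral estimate is contained in Proposition \ref{entropy}. Together with Proposition \ref{scale}, it shows that the normalized volume tends to $v$ and that $\int|P-I|\to0$. It also gives $\int(\tr P-C)_+\leq Ce^{-\tau}\leq C\sigma$. The number $r_*$ is bounded below by Proposition \ref{nc}. It is bounded above because the volume is bounded and some point has $\iota\geq r_*$. Thus Lemma \ref{limit} applies to any times $\tau_i\to\infty$ and any points $z_i$ with $r(z_i)$ bounded. Each limit group has covolume at most $v$, so it is a lattice.

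For a finite set $S\subset\Gamma$ containing a noncommuting pair, let
\[
D_\tau(S)=\min_x\max_{\gamma\in S}d_\tau(x,\gamma x).
\]
This is continuous in $\tau$. The corresponding numbers for finite subsets of lattices form a countable set $\mathcal Z$. If $R\notin\mathcal Z$, there is $\tau(R)$ such that $D_\tau(S)\neq R$ for every $S$ and every $\tau\geq\tau(R)$. Otherwise a limit based at the minimizing points would give $R\in\mathcal Z$.

Now fix one limit $G$, along times $\tau_i$, and a finite list of generators of $G$. Choose $R\notin\mathcal Z$ larger than their displacements at the base point. Approximating lists $S_i$ satisfy $D_{\tau_i}(S_i)<R$, and so $D_{\tau(R)}(S_i)<R$. Up to conjugacy only finitely many lists of this length have the latter property. After translating the base points and passing to a subsequence, $S_i=S$ is constant.

By Lemma \ref{limit}, a word in $S$ is trivial exactly when its limit is. Hence $G\cong\langle S\rangle\subset\Gamma$. So $G$ contains no $\mathbb Z^2$, and $X=\mathbb H^3/G$ is compact. It follows that the diameters are bounded and that $(M,g(\tau_i))\to X$ together with its volume.

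Thus $\Gamma$ is generated by elements of bounded displacement. By Lemma \ref{limit} these lie in $\langle S\rangle$ for large $i$, so $\Gamma\cong G$. The injectivity radius is bounded below, since otherwise nontrivial elements would converge to an element of $G$ with a fixed point, that is, to the identity. Every sequence of times has a subsequence as above, and $X$ is unique by rigidity. Finally $v=\vol X$.
\end{proof}

\section{A pointwise estimate}

We pass to pointwise convergence by truncating an entropy, following De Giorgi. Let $F=f+\varphi$. By (\ref{finite}) and Proposition \ref{entropy}, $\int F\leq Ce^{-\tau}$. By (\ref{phi}) and (\ref{R}),
\begin{equation}\label{global}
L_*F\leq\dv Z-\mathcal G+CF+3N1_{n\geq3},\qquad Z=-3Z_{P-I}-3Z_{W-I/3}.
\end{equation}
As a function of $P$, $F$ has a nondegenerate minimum at $I$. So there is $\delta_0>0$ such that on $\{F\leq\delta_0\}$ we have $n<2$, $\mathcal G\geq c|\nabla P|^2$ and, by (\ref{LP}),
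\begin{equation}\label{local}
L_*F\leq-c|\nabla P|^2+CF,\qquad|Z||\nabla F|\leq CF|\nabla P|^2 .
\end{equation}
By Theorem \ref{A} and Lemma \ref{sob}, the Sobolev inequality holds with a uniform constant for functions supported on sets of small volume.

\begin{proposition}\label{ext}
For each sufficiently small $\delta>0$ there are $\epsilon>0$ and $t_0$ with the following property. If $t\geq t_0$ and $\tr P+H^{-1}\leq e^\Lambda$ on $M\times[t,2t]$, where $\Lambda=\epsilon t^{1/4}$, then $F\leq\delta$ at time $2t$.
\end{proposition}

\begin{proof}
The interval $[t,2t]$ corresponds to an interval $[\tau_0,\tau_1]$ of fixed length. Let $\ell=\delta e^{C_1(\tau-\tau_1)}$ with $C_1$ large, and put
\[
U=\{F>\ell\},\qquad m=\int(F-\ell)_+,\qquad E=|U|+\int_{\ell<F<\delta_0}|\nabla P|^2 .
\]
For fixed $\delta$, both $m$ and $|U|$ are $O(t^{-1/4})$.

\emph{Step 1: the decay of $m$.} By convexity of the positive part,
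\[
m'\leq\int_U\big(L_*F+(3-C_1)\ell\big).
\]
Let $\zeta(F)$ equal $0$ for $F\leq\delta$ and $1$ for $F\geq\delta_0$, and be linear in $\log F$ in between. Estimate $(1-\zeta)L_*F$ by (\ref{local}) and $\zeta L_*F$ by (\ref{global}). The divergence term contributes
\[
-\int\zeta'\langle\nabla F,Z\rangle\leq\frac C{\log(\delta_0/\delta)}\int_{\delta<F<\delta_0}|\nabla P|^2,
\]
which is absorbed if $\delta$ is small. By (\ref{ul}) with $\lambda=2$ and the Sobolev inequality,
\[
3\int_{n\geq3}N\leq\Big(\frac12+C\varepsilon(t)^{2/3}\Big)\int_{n>2}\mathcal G ,
\]
which is absorbed at large times. For large $C_1$ we conclude that
\begin{equation}\label{ode}
m'\leq-cE+Cm .
\end{equation}
From here on $\delta\leq\delta_0/4$ is fixed, and constants may depend on it.

\emph{Step 2: a lower bound for $E$.} We may assume $\Lambda\geq1$. We claim that $m\leq CE^{4/3}$ whenever $0<E\leq c_2/\Lambda$, for a small constant $c_2$. Let $u=(\min\{F,\delta_0\}-\ell)_+$. The Sobolev inequality gives
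\[
\int u\leq CE^{4/3},\qquad|\{F\geq\delta_0/2\}|\leq CE^3 .
\]
Let $\eta(F)$ be a cutoff equal to $0$ for $F\leq\delta_0/2$ and to $1$ for $F\geq\delta_0$. Let $d\nu=\eta\tr P\,d\mu$, with total mass $\mathcal M$. Since $F\leq C(\tr P+\Lambda)$,
\[
m\leq C(E^{4/3}+\Lambda E^3+\mathcal M).
\]
It suffices to prove $\mathcal M\leq E^2$. By the Bianchi identity,
\[
\int|\dv(\eta P)|=\int|P\nabla\eta|\leq CE^2 .
\]

We now test $\eta P$ with a radial field, as in the monotonicity formula for varifolds. Fix $x\in M$, let $d=d(x,\cdot)$, and put $s=Ee^{-\Lambda}$. The field $\log(1+d/s)\nabla d$ has covariant derivative at least $(d+s)^{-1}I$ within the injectivity radius. Cutting it off at a fixed radius and integrating by parts gives
\begin{equation}\label{pot}
\int_M\frac{d\nu}{d+s}\leq C\log(1/s)\,(\mathcal M+E^2).
\end{equation}

Testing $P$ with the field $d\nabla d$ shows that $b^{-1}\int_{B(x,b)}\tr P$ is nondecreasing for $b$ below the injectivity radius. As $\int_M\tr P\leq C$, (\ref{area}) gives $|B(x,b)|\leq Cb^3$. Hence $\int_{d<s}d\nu/d\leq Ce^\Lambda s^2\leq CE^2$, and (\ref{pot}) holds with $d$ in place of $d+s$. The same volume bound gives
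\[
\int_Md(x,z)^{-2}d(y,z)^{-2}\,d\mu(z)\leq C/d(x,y).
\]
Integration along rays gives $u(x)\leq C\int(|\nabla u|+u)\,d^{-2}d\mu$, since the volume element is at least Euclidean. As $u\geq\delta_0/4$ on the support of $\nu$, the Cauchy--Schwarz inequality yields
\[
\mathcal M^2\leq CE\iint\frac{d\nu(x)\,d\nu(y)}{d(x,y)}
\leq CE\big(\Lambda+\log(1/E)\big)\,\mathcal M(\mathcal M+E^2).
\]
For small $c_2$ the coefficient is at most $\frac12$, and $\mathcal M\leq E^2$. This proves the claim.

\emph{Step 3: extinction.} We have shown that $E\geq c\min\{m^{3/4},\Lambda^{-1}\}$. Now $m$ is small and $\Lambda m\leq C\epsilon$, so the term $Cm$ in (\ref{ode}) is absorbed. Thus $m$ reaches zero within time $C(m^{1/4}+\Lambda m)|_{\tau_0}$ and stays there. This time is less than $\tau_1-\tau_0$ if $\epsilon$ is small and $t_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Normalizing changes the logarithm in the hypothesis by $O(\log t)$. So Proposition \ref{ext} gives arbitrarily late times $t$ at which $F\leq\delta$. By (\ref{local}) and the maximum principle, $F\leq C\delta<\delta_0$ on $[t,2t]$, with $C$ independent of $\delta$. The proposition then applies on $[t,2t]$, and by induction on all later dyadic intervals. Since $\delta$ is arbitrary, $p=P-I$ tends to zero uniformly.

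The derivative estimates follow by the method of Bernstein and Shi \cite{Shi}. For small $|p|$, (\ref{LP}) gives
\[
L|p|^2\leq-|\nabla P|^2+C|p|^2,\qquad
L|\nabla P|^2\leq-|\nabla^2P|^2+C(1+|\nabla P|^4).
\]
Fix a small $b>0$. Once $|p|^2\leq b/100$, the function $Y=(b+|p|^2)|\nabla P|^2$ satisfies $LY\leq-cY^2+C$, so it is bounded. If the derivatives of order less than $k$ are bounded, where $k\geq2$, then
\[
L|\nabla^kP|^2\leq-|\nabla^{k+1}P|^2+C(1+|\nabla^kP|^3).
\]
Hence $Y=(b+|\nabla^{k-1}P|^2)|\nabla^kP|^2$, now with $b$ large, again satisfies $LY\leq-cY^2+C$.

All derivatives of the curvature are therefore bounded. The injectivity radius is bounded below and $\int|p|^2\leq Ce^{-\tau}$. By interpolation every $|\nabla^kp|$ decays exponentially in $\tau$. Integrating $\partial_\tau g=2(h-g)$ gives smooth convergence to a metric with $P=I$.
\end{proof}

\section{Conclusion}

Theorem \ref{A} settles the convergence part of the Chow--Hamilton conjecture in the Gromov--Hausdorff sense, with no pinching, symmetry or curvature bound. In particular, a single immortal solution on $M$ already realizes $\pi_1M$ as a cocompact hyperbolic lattice.

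Two things are missing from the full conjecture. The first is to exclude singularities in finite time. The second is to exclude an immortal solution for which $1+|\mathrm{Rm}|+H^{-1}$ exceeds $\exp(ct^{1/4})$ somewhere in every late interval $[t,2t]$. By Theorem \ref{B}, these are the only ways in which the conjecture can fail.

\end{document}
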